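\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Rs}{\mathcal{R}}
\newcommand{\Ds}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

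\begin{document}
\title{Generalized Wannier bases exist without a spectral gap\\ and yield polynomial bases of optimal degree\\ in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To understand which \emph{gapless} quantum systems admit localized orthonormal bases, we study generalized Wannier bases with prescribed energy windows. V.~Rossi and G.~Panati obstruct localized bases by turning them into Murray--von Neumann equivalences with extremely localized projections. We use the same equivalence to construct them. Theorem~\ref{main} shows that, if an outer window exceeds an inner one by a uniformly positive density of states, then some subspace lying between the two spectral subspaces has an almost exponentially localized orthonormal basis. This holds in any dimension, without periodicity and without topological assumptions. As a consequence we solve, in Theorem~\ref{poly}, Ul'yanov's problem on the minimal degree of polynomial Schauder bases for all spheres and, more generally, for all closed Riemannian manifolds.
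\end{abstract}

\section{Introduction}

A Wannier basis describes a range of energies of a quantum system by orthonormal functions which are localized in space. For insulators, the existence of such a basis is a topological question. In the periodic case it is decided, for $d\le 3$, by the Chern numbers \cite{MPPT}, and the decay which survives the obstruction is studied in \cite{MPPT,BTY}. Without periodicity, sufficient localization forces Chern triviality \cite{MMP,LS} and triviality in the $K$-theory of the Roe algebra \cite{LT,RP}. The converse implication has recently been proved on $\Z^2$ by Bols \cite{Bols}. All these works start from a given projection, typically the one defined by a spectral gap.

In a metal no such projection is available. Following Souza, Marzari and Vanderbilt \cite{SMV}, one fixes an inner energy window $K$ and an outer window $\Omega\supset K$. Denoting by $E_I$ the spectral projections of the Hamiltonian, one looks for a projection $P$ such that
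\begin{enumerate}[label=(\roman*)]
\item $E_K\le P\le E_\Omega$;
\item $\Ran P$ has a well-localized orthonormal basis.
\end{enumerate}
This procedure, known as \emph{disentanglement}, is a standard numerical tool (see also \cite{DLL}), but little is known about the existence of $P$. The closest result we know is due to Cornean, Gontier, Levitt and Monaco \cite{CGLM}. For three-dimensional periodic systems with generic band crossings, they represent $N$ bands by $N+1$ rapidly decaying Wannier functions per cell. Their proof relies on the Bloch decomposition, and the outer window is not prescribed.

A similar difficulty is met in approximation theory. Faber \cite{Faber} proved that no Schauder basis of $C[0,1]$ consists of polynomials of degrees $0,1,2,\dots$, and Ul'yanov \cite{Ul} asked how slowly the degrees can grow. In one variable the answer is $(1+\eps)n$, as shown by Privalov \cite{Pr1,Pr2}. Orthonormal bases with this growth were found by Lorentz and Sahakian \cite{LoSa} on the circle and by Skopina \cite{Sk} on the interval; see \cite{DMP} for the two-dimensional torus. These constructions use translations or one-variable orthogonal polynomials. On spheres and manifolds there are localized polynomial \emph{frames} \cite{NPW,GP,CKP}, which are redundant, and orthonormal wavelets \cite{AH}, which are not polynomials. To our knowledge, Ul'yanov's problem has remained open already on $S^2$.

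In this paper we answer both questions with one construction. We prove that $P$ exists as soon as $\Omega\setminus K$ carries a uniformly positive density of states (Theorem~\ref{main}). Applying this to the Laplacian at all scales simultaneously, we obtain on every closed manifold an orthonormal Schauder basis of localized polynomials whose degrees exceed those of the eigenfunctions by a factor $1+\eps$ at most. We also show that $\eps$ cannot tend to zero (Theorem~\ref{poly}).

Our starting point is the argument of Rossi and Panati \cite{RP}. They map a localized basis onto an extremely localized one, and show by a weighted Cauchy--Schwarz inequality that the resulting partial isometry is a norm limit of operators of finite propagation. We build the partial isometry first and read off the basis afterwards. Their estimate lets us cut a local operator into independent finite blocks, up to a defect near the cuts. The defect is then stored in a small stock of states with energies in $\Omega\setminus K$. This last step is an absorption argument, in the spirit of Davidson's work on almost commuting matrices \cite{Dav} and of cancellation for vector bundles of large rank.

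In comparison with \cite{CGLM}, we allow any dimension, arbitrarily close windows and non-periodic systems. On the other hand, for a periodic system our basis is invariant only under a sublattice, and we do not estimate how the localization length grows as $\Omega$ shrinks to $K$.

\section{Preliminaries and main results}

\subsection{Local operators: a short review}

We work on a discrete set which labels the unit cells of the position space. Infinite distances are allowed, so that a sequence of spaces can be treated at once, with uniform constants.

\begin{dfn}\label{space}
Let $X$ be a countable set with a metric $\di$ taking values in $[0,\infty]$, and let $B_r(x)$ denote its closed balls. A \emph{tiling} is a partition of $X$ into sets of uniformly bounded diameter. For a tile $Q$ we put $\partial_RQ:=\{x\in Q: B_R(x)\not\subseteq Q\}$. We call $X$ \emph{admissible} if
\begin{enumerate}[label=(\roman*)]
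\item $|B_r(x)|\le C(1+r)^d$ for some $C,d$ and all $x,r$;
\item for all $R,\eps>0$ there is a tiling with $|\partial_RQ|\le\eps|Q|$ for every tile $Q$.
\end{enumerate}
\end{dfn}

For instance $\Z^d$ is admissible, the tiles being large cubes. From now on we fix an admissible $X$ and an exponent $\alpha\in(0,1)$. The letters $C,c$ denote positive constants which may change from line to line.

A \emph{space over $X$} is a Hilbert space $\K=\bigoplus_{x\in X}\K_x$. It is of \emph{finite type} if $\sup_x\dim\K_x<\infty$. We write $\chi_Z$ for the projection onto $\bigoplus_{x\in Z}\K_x$, and $T(x,y):=\chi_xT\chi_y$. Scalars may be real or complex; in the real case one complexifies to use Cauchy's formula or Fourier integrals.

\begin{dfn}
An operator $T$ between spaces over $X$ is \emph{local} if
\begin{equation}\label{local}
\norm{T(x,y)}\le C_0\,e^{-c_0\,\di(x,y)^\alpha},\qquad \forall x,y\in X,
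\end{equation}
for some $C_0,c_0>0$. We denote by $T^R$ the operator obtained from $T$ by deleting the entries with $\di(x,y)>R$.
\end{dfn}

Part (i) of the next lemma is the estimate of \cite{RP}, in our notation. Part (ii) goes back to Combes and Thomas and to Jaffard \cite{Jaf}.

\begin{lemma}\label{algebra}
Sums, products and adjoints of local operators are local. Moreover, if $T$ is local, then
\begin{enumerate}[label=(\roman*)]
\item $\norm{T-T^R}\to0$ as $R\to\infty$;
\item $F(T)$ is local whenever $T=T^*$ and $F$ is holomorphic near the spectrum of $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim follows from the triangle inequality for $\di^\alpha$ and from polynomial growth.

(i). Put $w(x,y):=e^{c_0\di(x,y)^\alpha}$ and $m:=\sup_y\sum_xw(x,y)\norm{T(x,y)}^2<\infty$, where pairs at infinite distance are omitted. By the Cauchy--Schwarz inequality and Tonelli's Theorem,
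\begin{align*}
\norm{(T-T^R)^*u}^2&\le\sum_y\Big(\sum_{x:\,\di(x,y)>R}\norm{T(x,y)}\norm{\chi_xu}\Big)^2\\
&\le m\norm{u}^2\,\sup_x\sum_{y:\,\di(x,y)>R}w(x,y)^{-1}.
\end{align*}
The supremum tends to zero by polynomial growth. Without the restriction on $\di(x,y)$, the same computation shows that \eqref{local} implies $\norm T\le C\,C_0$, where $C$ depends only on $c_0$, $\alpha$ and $X$.

(ii). Let $\rho:=\min\{\di(\cdot,y)^\alpha,n\}$ and $0<\mu\le c_0/2$. The entries of $e^{\mu\rho}Te^{-\mu\rho}-T$ are bounded by $C\mu\, e^{-c_0\di^\alpha/4}$. Hence its norm is $O(\mu)$, uniformly in $y$ and $n$. For small $\mu$ it follows that $e^{\mu\rho}(T-z)^{-1}e^{-\mu\rho}$ is bounded, uniformly in $y$, $n$ and in $z$ on a contour around the spectrum. We take the $(x,y)$ entry, let $n\to\infty$ and apply Cauchy's formula.
\end{proof}

\subsection{Generalized Wannier bases and energy windows}

\begin{dfn}\label{GWB}
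Let $P$ be a projection on a space over $X$. A \emph{generalized Wannier basis} (GWB) for $P$ is an orthonormal basis $\{\psi_\ga\}_{\ga\in\D}$ of $\Ran P$, together with centers $x_\ga\in X$, such that
\begin{enumerate}[label=(\roman*)]
\item the number of $\ga$ with $x_\ga=x$ is bounded uniformly in $x$;
\item $\sum_x e^{c\,\di(x,x_\ga)^\alpha}\norm{\chi_x\psi_\ga}^2\le C$ for all $\ga\in\D$.
\end{enumerate}
If a GWB exists, we say that $P$ is a \emph{Wannier projection}.
\end{dfn}

In $\R^d$ the centers can be displaced to a uniformly discrete set, so such a basis is $s$-localized for every $s$ in the sense of \cite{RP}. Placing $\delta_\ga$ at $x_\ga$ makes $\ell^2(\D)$ a space of finite type. Then (ii) is equivalent to the locality of $W:=\sum_\ga|\psi_\ga\rangle\langle\delta_\ga|$, which is the adjoint of the operator used in \cite{RP}. Therefore
\begin{equation}\label{equiv}
\begin{gathered}
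P\text{ is a Wannier projection if and only if }P=WW^*\\
\text{for a local isometry $W$ defined on a space of finite type.}
\end{gathered}
\end{equation}
In particular, Wannier projections are local, and the orthogonal sum of two of them is Wannier. If $P$ is Wannier and a local operator $U$ is isometric on $\Ran P$, then $UPU^*$ is Wannier.

We now specify the Hamiltonians. Let $\G$ be the Gevrey class of real, compactly supported functions $g$ with $\sup|g^{(k)}|\le C^{k+1}(k!)^{1/\alpha}$ for all $k$. It contains cutoffs with values in $[0,1]$ between any compact set and any neighborhood of it. It is stable under multiplication by polynomials and under $g(\xi)\mapsto g(\xi^2-b)$, and its elements satisfy $|\hat g(t)|\le Ce^{-c|t|^\alpha}$ \cite[Ch.~1]{Rod}.

\begin{dfn}\label{regular}
A self-adjoint operator $H$ on a space $\Hi$ over $X$ is \emph{regular} if
\begin{enumerate}[label=(\roman*)]
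\item $g(H)$ is local for every $g\in\G$;
\item for every compact $I\subset\R$ and every $\delta>0$ there is a projection $D=\bigoplus_xD_x$, with $D_x$ acting on $\Hi_x$ and of uniformly bounded rank, such that $\norm{(1-D)E_I}\le\delta$.
\end{enumerate}
A compact set $J\subset\R$ is \emph{uniformly populated} if $\inf_x\norm{E_J\chi_{B_r(x)}}>0$ for some $r$.
\end{dfn}

The last condition is our notion of uniformly positive density of states: every ball of a fixed radius supports a state with non-negligible weight in $J$.

\subsection{Main results}

We can now state that the disentanglement problem has a solution.

\begin{thm}\label{main}
Let $H$ be regular, let $K\subset\R$ be compact and let $\Omega\supset K$ be open. If $\Omega\setminus K$ contains a uniformly populated compact set, then there exists a Wannier projection $P$ such that
\[
E_K\le P\le E_\Omega .
\]
\end{thm}

The decay cannot be exponential in general. Indeed, for the Laplacian on $\R^d$ and bounded $\Omega$, the elements of $\Ran E_\Omega$ have compactly supported Fourier transform.

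For the second result, let $M$ be a closed connected smooth Riemannian manifold of dimension $d\ge1$, with Laplacian $\Delta\ge0$. The eigenvalues $\mu_1\le\mu_2\le\dots$ of $\sqrt\Delta$, repeated with multiplicity, are called \emph{frequencies}. A \emph{polynomial} on $M$ is a finite linear combination $f$ of eigenfunctions, and $\deg f$ is the largest frequency occurring in it.

\begin{thm}\label{poly}
\begin{enumerate}[label=(\roman*)]
\item For every $\eps>0$ and $\alpha\in(0,1)$ there is an orthonormal basis $\{\psi_n\}_{n\ge1}$ of $L^2(M)$, made of real polynomials, which is a Schauder basis of $C(M)$ and of $L^r(M)$ for $1\le r<\infty$. All frequencies of $\psi_n$ lie in $[(1+\eps)^{-1}\mu_n,(1+\eps)\mu_n]$, and there are points $p_n\in M$ such that
\[
|\psi_n(p)|\le C(1+\mu_n)^{d/2}\,e^{-c(\mu_n\dist(p,p_n))^\alpha},\qquad\forall p\in M,\ n\ge1.
\]
\item Every Schauder basis $\{f_n\}_{n\geq 1}$ of $C(M)$ made of polynomials satisfies
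\[
\limsup_{n\to\infty}\frac{\deg f_n}{\mu_n}>1.
\]
\end{enumerate}
\end{thm}

On $S^d$ these polynomials are the restrictions of the algebraic ones, and spherical harmonics of degree $k$ have frequency $\sqrt{k(k+d-1)}$. Let $k_n$ be the degree of the $n$-th spherical harmonic. The Theorem then says that Schauder bases of algebraic degree at most $(1+\eps)k_n$ exist for every $\eps>0$, while degree $(1+o(1))k_n$ is impossible.

\subsection{Application to metals and to Landau levels}\label{models}

Let $X=\Z^d$ and consider the following Hamiltonians, which are regular by Lemma~\ref{examples} below:
\begin{enumerate}[label=(\alph*)]
\item bounded self-adjoint operators of finite range on $\ell^2(\Z^d;\C^m)$;
\item $(-i\nabla-\mathbf a)^2+v$ on $L^2(\R^d)=\bigoplus_xL^2(x+[0,1)^d)$, where $v$ is real and bounded and $\mathbf a$ is smooth with bounded magnetic field.
\end{enumerate}

\begin{cor}\label{metal}
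Let $H_0$ be of type (a) or (b) and commute with the translations, or magnetic translations, of a lattice. Let $H=H_0+v$, where $v$ is any real potential with $|v|\le w$. If $[E_*-w,E_*+w]\subset\Omega\setminus K$ for some $E_*\in\sigma(H_0)$, then the conclusion of Theorem~\ref{main} holds.
\end{cor}
\begin{proof}
Choose $\delta>0$ such that $J:=[E_*-w-2\delta,E_*+w+2\delta]\subset\Omega\setminus K$. By Weyl's criterion there is a compactly supported unit vector with $\norm{(H_0-E_*)f}\le\delta$. Each of its lattice translates $f'$ satisfies $\norm{(1-E_J)f'}\le(w+\delta)/(w+2\delta)<1$. Hence $J$ is uniformly populated.
\end{proof}

For a periodic system ($w=0$) only two cases occur. Either $\Omega\setminus K$ misses the spectrum, so that $P=E_K$ is forced and we are in the theory of insulators, or the disentanglement problem is solvable. If $H$ commutes with the translations of $\Z^d$, all choices in the proof can be made periodically, and the basis is invariant under a sublattice $L\Z^d$.

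For a disordered metal, take $H=-\sum_i\partial_i^2+v$ with an arbitrary $|v|\le w$, and let $E_F\geq0$. For every $\eps>0$, the whole Fermi sea is contained in the span of a GWB with energies below $E_F+2w+\eps$.

Finally, let $H$ be the Landau Hamiltonian and let $K$ be its lowest level. If $\Omega$ contains no other level, no GWB exists \cite{MMP,LT}. So the hypothesis of Theorem~\ref{main} cannot be dropped. If $\Omega$ contains one more level, a GWB exists, although both $E_K$ and $E_\Omega$ are topologically non-trivial.

\section{Proofs}

\subsection{Proof of the main Theorem}

We need two notions. Given a tiling, an operator is \emph{block-diagonal} if it intertwines the projections $\chi_Q$ for every tile $Q$. Bounded block-diagonal operators are local. A block-diagonal projection on a space of finite type is Wannier, since one can choose an orthonormal basis in each block. It plays the role of the extremely localized projections of \cite{RP}.

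\begin{dfn}
A \emph{reservoir} is a local isometry $Y:\Rs\to\Hi$, where $\Rs$ is of finite type and, for some $r$, every ball $B_r(x)$ contains a point $y$ with $\Rs_y\ne0$.
\end{dfn}

The following three lemmas are proved in Section~\ref{tech}.

\begin{lemma}\label{stable}
Let $P_0$ be a Wannier projection and let $h$ be local and self-adjoint, with $\norm{h-P_0}\le\frac18$. Then the spectral projection of $h$ onto $(\frac12,\infty)$ is Wannier.
\end{lemma}

\begin{lemma}\label{reservoir}
Let $H$ be regular and let the open set $\mathcal O$ contain a uniformly populated compact set. Then there is a reservoir with range in $\Ran E_{\mathcal O}$.
\end{lemma}

\begin{lemma}\label{tiling}
Let $T:\K\to\K'$ be local, with $\K'$ of finite type. Let $Y:\Rs\to\Hi$ be a reservoir and let $\delta>0$. Then there exist a tiling, a set $Z\subseteq X$ and block-diagonal operators $A:\K\to\K'$ and $\iota:\K'\to\Rs$ such that
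\[
\norm{\chi_{X\setminus Z}T-A}\le\delta,\qquad \iota^*\iota=\chi_Z .
\]
\end{lemma}

The strategy is the following. For a smooth cutoff $\theta$, the map $f\mapsto(\sin\theta(H)f,\cos\theta(H)f)$ is a local isometry. Its first component has the required energies, and we have to dispose of the second one. Away from the boundaries of the tiles we make it small, by restricting $f$ to a suitable subspace of each tile. On the boundary layer $Z$ we move it into the reservoir. This solves the problem approximately, which is the key step.

\begin{prop}\label{key}
Under the hypotheses of Theorem~\ref{main}, there exist a Wannier projection $P_0\le E_\Omega$ and a function $\zeta\in\G$, with $0\le\zeta\le1$, $\zeta=1$ on $K$ and $\supp\zeta\subset\Omega$, such that
\[
\norm{(1-P_0)\zeta(H)}\le\tfrac1{16}.
\]
\end{prop}
\begin{proof}
Put $\delta:=10^{-4}$. Let $J\subset\Omega\setminus K$ be compact and uniformly populated, and choose disjoint open sets $\mathcal O_1\supset K$ and $\mathcal O_2\supset J$ in $\Omega$. Lemma~\ref{reservoir} gives a reservoir $Y:\Rs\to\Hi$ with range in $\Ran E_{\mathcal O_2}$.

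Choose $\theta\in\G$ with values in $[0,\frac\pi2]$, supported in $\mathcal O_1$ and equal to $\frac\pi2$ near $K$. Choose $\zeta$ as in the statement and supported in $\{\theta=\frac\pi2\}$. By Lemma~\ref{algebra}, the operators
\[
S:=\sin\theta(H),\qquad T:=\cos\theta(H)
\]
are local. They satisfy $S^2+T^2=1$ and $Y^*S=0$.

Let $D$ be given by Definition~\ref{regular}(ii) for $I:=\supp\theta$. Then $\Ds:=\Ran D$ is of finite type. Let $T_0:\Ds\to\Ds$ be the restriction of $DT$. We apply Lemma~\ref{tiling} to $T_0$ and obtain $Z$, $A$ and $\iota$. Let $N$ be the spectral projection of $A^*A$ onto $[0,\delta]$. It is block-diagonal, and
\begin{equation}\label{cut}
\norm{AN}\le\sqrt\delta,\qquad \norm{(1-N)f}\le\delta^{-1/2}\norm{Af},\quad\forall f\in\Ds .
\end{equation}
Define the local operator
\[
V:=S+Y\iota T_0:\Ds\to\Hi ,
\]
whose range is contained in $\Ran E_\Omega$.

We first show that $V$ is almost isometric on $\Ran N$. Since $Y^*S=0$, $Y^*Y=1$ and $\iota^*\iota=\chi_Z$, for $f\in\Ds$ we have
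\[
\norm{Vf}^2=\norm{Sf}^2+\norm{\chi_ZT_0f}^2=\norm f^2-\norm{(1-D)Tf}^2-\norm{\chi_{X\setminus Z}T_0f}^2 .
\]
As $1-T=E_I(1-T)$, it holds that $\norm{(1-D)Tf}=\norm{(1-D)E_I(1-T)f}\le\delta\norm f$. If $f\in\Ran N$, then \eqref{cut} gives $\norm{\chi_{X\setminus Z}T_0f}\le(\sqrt\delta+\delta)\norm f$. Therefore
\[
(1-5\delta)\norm f^2\le\norm{Vf}^2\le\norm f^2,\qquad\forall f\in\Ran N .
\]
Write $N=W_NW_N^*$ as in \eqref{equiv}. By Lemma~\ref{algebra}(ii), the operator
\[
W:=VW_N\,(W_N^*V^*VW_N)^{-1/2}
\]
is a local isometry, and its range is $V(\Ran N)$. Thus $P_0:=WW^*$ is Wannier and $P_0\le E_\Omega$.

Now let $u\in\Ran\zeta(H)$ be a unit vector. Then $Su=u$, $Tu=0$ and $\norm{u-Du}\le\delta$. Consequently $\norm{T_0Du}\le\norm{T(Du-u)}\le\delta$, whence $\norm{ADu}\le2\delta$. By \eqref{cut}, the vector $f:=NDu$ satisfies $\norm{f-u}\le2\sqrt\delta+\delta\le3\sqrt\delta$. It follows that
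\[
\norm{Vf-u}\le\norm{S(f-u)}+\norm{T(f-u)}\le6\sqrt\delta\le\tfrac1{16}.
\]
Since $Vf\in\Ran P_0$ and $\norm{\zeta(H)}\le1$, the claim follows.
\end{proof}

The order of the choices matters here. The reservoir and the rank of $D$ are fixed before the tiling, so the tiles can be taken as large as Lemma~\ref{tiling} requires.

\begin{proof}[Proof of Theorem~\ref{main}]
Take $P_0$ and $\zeta$ from Proposition~\ref{key}, write $\zeta$ for $\zeta(H)$, and consider the local self-adjoint operator
\[
h:=1-(1-\zeta)(1-P_0)(1-\zeta).
\]
We have $h-P_0=\zeta(1-P_0)+(1-\zeta)(1-P_0)\zeta$, so that $\norm{h-P_0}\le\frac18$. By Lemma~\ref{stable}, the spectral projection $P$ of $h$ onto $(\frac12,\infty)$ is Wannier. If $u\in\Ran E_K$, then $(1-\zeta)u=0$ and $hu=u$. If $E_\Omega u=0$, then $\zeta u=P_0u=0$ and $hu=0$. Hence $E_K\le P\le E_\Omega$.
\end{proof}

\subsection{Proof of Theorem~\ref{poly}}

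To obtain a basis of the whole space we have to subtract Wannier projections. A reservoir makes this possible.

\begin{prop}\label{cancel}
Let $P_1\le P_2$ be Wannier projections on $\Hi$. If $\Ran(P_2-P_1)$ contains the range of a reservoir $Y$, then $P_2-P_1$ is Wannier.
\end{prop}
\begin{proof}
By \eqref{equiv}, write $P_1+YY^*=W_1W_1^*$ and $P_2=W_2W_2^*$. The local operator $T:=W_1^*W_2$ satisfies $TT^*=1$ and $W_2T^*=W_1$. Apply Lemma~\ref{tiling} to $T$, with $\delta=\frac1{48}$.

The operator $F:=T^*\chi_{X\setminus Z}T$ is a local projection and $\norm{F-A^*A}\le3\delta$. Hence the spectrum of $A^*A$ lies within $3\delta$ of $\{0,1\}$. Its spectral projection $N$ onto $[0,\frac12]$ is block-diagonal and satisfies $\norm{(1-F)-N}\le6\delta=\frac18$. By Lemma~\ref{stable}, $1-F$ is Wannier. Then so is
\[
W_2(1-F)W_2^*=\Pi+W_1\chi_ZW_1^*,\qquad\text{where }\Pi:=P_2-P_1-YY^* .
\]
Since $\Pi Y=0$ and $\Pi W_1=0$, the local operator $U:=\Pi+Y\iota W_1^*$ satisfies
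\[
U^*U=\Pi+W_1\chi_ZW_1^*,\qquad UU^*=\Pi+Y\iota\iota^*Y^* .
\]
Thus $UU^*$ is Wannier. The projection $Y(1-\iota\iota^*)Y^*$ is Wannier too, because $1-\iota\iota^*$ is block-diagonal. Their orthogonal sum is $P_2-P_1$.
\end{proof}

We now put all scales of $M$ into one space. Let $q:=(1+\eps)^{1/3}$ and $\lambda_j:=q^{2j}$ for $j\ge j_0\ge0$, and let $k_j$ be the integer part of $\log_2\lambda_j$. Fix a smooth triangulation of $M$, and identify each simplex with $[0,1]^d$ by a bi-Lipschitz map. Let $X_j$ be the set of images of the dyadic cubes of side $2^{-k_j}$, which we call \emph{boxes}. The distance between two boxes in $X_j$ is $\lambda_j$ times the distance between the images of their centers. We set
\begin{equation}\label{scales}
X:=\bigsqcup_{j\ge j_0}X_j,\qquad \Hi:=\bigoplus_{j\ge j_0}L^2(M;\R),\qquad H:=\bigoplus_{j\ge j_0}\lambda_j^{-2}\Delta .
\end{equation}
Different $X_j$ are at infinite distance, and $\Hi_x$ is the $L^2$-space of the box $x$.

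\begin{lemma}\label{examples}
The space $X$ in \eqref{scales} is admissible. The operator $H$ in \eqref{scales} and the operators (a), (b) of Section~\ref{models} are regular. For $H$ in \eqref{scales}, any given compact interval $J\subset(0,\infty)$ of positive length is uniformly populated if $j_0$ is large enough.
\end{lemma}

The proof is again postponed to Section~\ref{tech}.

\begin{proof}[Proof of Theorem~\ref{poly}(i)]
Choose $j_0$ so large that both $(1,q^2)$ and $(q^2,q^4)$ contain a uniformly populated interval. Theorem~\ref{main}, with $K=[0,1]$ and $\Omega=(-1,q^2)$, gives a Wannier projection $P$. Being local, it splits as $P=\bigoplus_jP_j$. The range of $P_j$ contains all polynomials of degree at most $\lambda_j$, and it consists of polynomials of degree less than $q\lambda_j$. In particular, $P_j$ increases strongly to the identity.

Let $P^+$ act as $P_{j+1}$ on the $j$-th summand of $\Hi$. Since $\lambda_{j+1}/\lambda_j$ is constant, $P^+$ is Wannier: it suffices to assign each center to a box of $X_j$ which contains it. Moreover $P^+-P\ge E_{(q^2,q^4)}$. By Lemma~\ref{reservoir} and Proposition~\ref{cancel}, $P^+-P$ is Wannier. So each $P_{j+1}-P_j$ has a GWB, with constants independent of $j$, whose elements have frequencies in $(\lambda_j,q^3\lambda_j)$.

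We list first the eigenfunctions of frequency at most $\lambda_{j_0}$, in order, and complete them to an orthonormal basis of $\Ran P_{j_0}$. Then we list the GWBs of $P_{j+1}-P_j$ for $j=j_0,j_0+1,\dots$, each in any order. This defines $\{\psi_n\}$. If $\psi_n$ belongs to the $j$-th GWB, then $\operatorname{rank}P_j<n\le\operatorname{rank}P_{j+1}$, so $\mu_n\in(\lambda_j,q^3\lambda_j)$ as well. For the functions completing the basis of $\Ran P_{j_0}$, the same holds with the interval $(\lambda_{j_0},q\lambda_{j_0})$. This proves the claim on the frequencies.

We turn to pointwise bounds. Let $\psi_\ga$ belong to the GWB of $P_j$ or of $P_{j+1}-P_j$, and let $p_\ga$ be a point of the box $x_\ga$. Interior elliptic regularity in the metric rescaled by $\lambda_j$ gives
\[
|\psi_\ga(p)|\le C\lambda_j^{d/2}\sum_{k=0}^d\norm{(\lambda_j^{-2}\Delta)^k\psi_\ga}_{L^2(B(p,1/\lambda_j))} .
\]
Take $g\in\G$ equal to $1$ on $[0,q^6]$ and put $g_k(t):=t^kg(t)$. Then $(\lambda_j^{-2}\Delta)^k\psi_\ga=g_k(H)\psi_\ga$, and $g_k(H)$ is local. Therefore
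\begin{equation}\label{pointwise}
|\psi_\ga(p)|\le C\lambda_j^{d/2}e^{-c(\lambda_j\dist(p,p_\ga))^\alpha}.
\end{equation}
This is the claimed decay, after enlarging $C$ to cover the finitely many initial elements.

By \eqref{pointwise} and Definition~\ref{GWB}(i), for each of these GWBs we have $\norm{\psi_\ga}_{L^1}\le C\lambda_j^{-d/2}$ and $\sum_\ga|\psi_\ga(p)|\le C\lambda_j^{d/2}$. Hence
\[
\sup_p\int_M\sum_\ga|\psi_\ga(p)\psi_\ga(p')|\,\di p'\le C ,
\]
uniformly in $j$. Apart from finitely many, each partial sum operator of $\{\psi_n\}$ equals some $P_j$ plus the projection onto a part of the GWB of $P_{j+1}-P_j$. By the Schur test, the partial sum operators are uniformly bounded on $C(M)$ and on every $L^r(M)$. They eventually fix each polynomial, and polynomials are dense. So the expansions converge, and their coefficients are unique by orthonormality.
\end{proof}

For the lower bound we use two standard facts \cite[Ch.~14]{Zw}. The first is Weyl's law $n(\lambda):=\#\{n:\mu_n\le\lambda\}\sim c\lambda^d$. For the second, let $G\in C_c^\infty(\R)$ and let $\check g$ be the inverse Fourier transform on $\R^d$ of $g(\xi):=G(|\xi|^2)$, regarded as a function of the radius. Then $G_\lambda:=G(\lambda^{-2}\Delta)$ is bounded on $C(M)$ uniformly in $\lambda\ge1$, and its kernel satisfies
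\begin{equation}\label{kernel}
G_\lambda(p,p')=\lambda^d\big(\check g(\lambda\dist(p,p'))+o(1)\big),\qquad\lambda\to\infty,
\end{equation}
uniformly in $p,p'$.

\begin{proof}[Proof of Theorem~\ref{poly}(ii)]
Suppose that $\limsup\deg f_n/\mu_n\le1$. Let $\Sigma_\lambda$ be the basis projection onto the first $n(\lambda)$ elements, so that $\kappa:=\sup_\lambda\norm{\Sigma_\lambda}<\infty$. Its range lies in the space $\mathcal E$ of polynomials of degree at most $\lambda'$, where $\lambda\le\lambda'=(1+o(1))\lambda$. By Weyl's law it has codimension $o(\lambda^d)$ in $\mathcal E$.

Let $G=G^-+G^+$ be real, with $G^-\in C_c^\infty(-\infty,1)$ and $G^+\in C_c^\infty(1,\infty)$. For large $\lambda$ we have $G^+_\lambda\Sigma_\lambda=0$, so $\tr(\Sigma_\lambda G_\lambda^+)=0$. Since $\Ran G^-_\lambda\subseteq\mathcal E$, the operator $(1-\Sigma_\lambda)G^-_\lambda$ has rank $o(\lambda^d)$. Its norm on $C(M)$ is bounded, so its trace, which is the sum of its eigenvalues, is $o(\lambda^d)$. Consequently
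\[
\tr G^-_\lambda=\tr(\Sigma_\lambda G_\lambda)+o(\lambda^d)=\int_M\big(\Sigma_\lambda G_\lambda(\cdot,p)\big)(p)\,\di p+o(\lambda^d).
\]
The integral is at most $\kappa\vol(M)\sup|G_\lambda(\cdot,\cdot)|$ in absolute value. We divide by $\lambda^d\vol(M)$ and apply \eqref{kernel} to both sides. This yields
\begin{equation}\label{dual}
\Big|\int_{|\xi|<1}g(\xi)\,\di\xi\Big|\le C\norm{\check g}_\infty ,
\end{equation}
with $C$ independent of $G$. By density, \eqref{dual} holds for all real radial $g\in L^1(\R^d)$. Taking real and imaginary parts and averaging over $O(d)$, it extends to all $g\in L^1(\R^d)$. By the Riesz representation theorem, the indicator function of the unit ball then agrees almost everywhere with the Fourier transform of a finite measure. This is impossible, since the latter is continuous.
\end{proof}

\subsection{Proofs of technical results}\label{tech}

\begin{proof}[Proof of Lemma~\ref{stable}]
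This is the Kato--Nagy argument. The spectrum of $h$ lies within $\frac18$ of $\{0,1\}$. So the spectral projection $P$ is local by Lemma~\ref{algebra}(ii), and $\norm{P-P_0}\le\frac14$. Write $P_0=WW^*$ as in \eqref{equiv}. Then $W^*PW\ge\frac34$, and $PW(W^*PW)^{-1/2}$ is a local isometry. Its range is $\Ran PP_0$, which equals $\Ran P$ because $PP_0P\ge\frac34P$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{reservoir}]
Let $J\subset\mathcal O$ be compact and uniformly populated, and take $\phi\in\G$ supported in $\mathcal O$ and equal to $1$ on $J$. There exist $r,b>0$ and unit vectors $f_x$, supported in $B_r(x)$, with $\norm{\phi(H)f_x}^2\ge3b$ for all $x$. Put $T:=\phi(H)^2$ and, by Lemma~\ref{algebra}(i), choose $R$ with $\norm{T-T^R}\le b$.

Let $\Gamma\subseteq X$ be a maximal set with pairwise distances larger than $R+2r$. It meets every ball of radius $R+2r$. The map $F:\ell^2(\Gamma)\to\Hi$, $F\delta_x:=f_x$, is a local isometry. The matrix $F^*T^RF$ is diagonal, with entries at least $2b$, so $F^*TF\ge b$. Then $Y:=\phi(H)F(F^*TF)^{-1/2}$ is the required reservoir.
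\end{proof}

\begin{proof}[Proof of Lemma~\ref{tiling}]
Let $\Gamma:=\{y:\Rs_y\ne0\}$, which meets every ball of some radius $r$. Put $\nu:=\sup_x|B_r(x)|$ and $m:=\sup_x\dim\K'_x$. By Lemma~\ref{algebra}(i), choose $R\ge r$ with $\norm{T-T^R}\le\delta$. Then choose a tiling with $|\partial_RQ|\le\eta|Q|$ for all tiles, where $\eta:=(1+m\nu)^{-1}$. Set
\[
Z:=\bigcup_Q\partial_RQ,\qquad A:=\chi_{X\setminus Z}T^R .
\]
If $x\in Q\setminus Z$, then $B_R(x)\subseteq Q$. Hence $A$ is block-diagonal, and clearly $\norm{\chi_{X\setminus Z}T-A}\le\delta$. For the same reason, each point of $Q\setminus Z$ lies within distance $r$ of $\Gamma\cap Q$. Therefore
\[
\dim\chi_Q\Rs\ge|\Gamma\cap Q|\ge\frac{(1-\eta)|Q|}{\nu}=m\eta|Q|\ge\dim\chi_{Z\cap Q}\K' .
\]
We let $\iota$ embed $\chi_{Z\cap Q}\K'$ isometrically into $\chi_Q\Rs$ for each $Q$, and vanish on $\chi_{X\setminus Z}\K'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{examples}]
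\emph{Admissibility.} The boxes in $X_j$ have diameter comparable to $\lambda_j^{-1}$ and volume comparable to $\lambda_j^{-d}$. This gives polynomial growth, uniformly in $j$. Fix an integer $\ell$. If $k_j<\ell$, we take $X_j$ as a single tile, and $\partial_RX_j=\emptyset$. Otherwise we group the boxes into dyadic cubes of side $2^{\ell-k_j}$. The tiles have diameter at most $C2^\ell$. A geodesic leaving a tile crosses its boundary, and the charts are bi-Lipschitz. So $\partial_RQ$ is contained in the outer $C(1+R)$ layers of boxes of $Q$, and $|\partial_RQ|\le C(1+R)2^{-\ell}|Q|$.

\emph{Locality of $g(H)$.} In case (a), insert the Combes--Thomas bound $\norm{e^{itH}(x,y)}\le e^{C|t|-|x-y|}$ in the Fourier representation of $g(H)$ for $|t|\le|x-y|/(2C)$, and use the decay of $\hat g$ for the remaining $t$. In the other two cases choose $b$ with $H+b\ge0$, and put $G(\xi):=g(\xi^2-b)$. Then
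\[
g(H)=\frac1{2\pi}\int_\R\hat G(t)\cos\big(t\sqrt{H+b}\big)\,\di t .
\]
The wave operator $\cos(t\sqrt{H+b})$ enlarges supports by at most $|t|$ \cite{CGT}, measured in the rescaled metric in the case \eqref{scales}. Hence $\norm{g(H)(x,y)}\le\int_{|t|\ge\di(x,y)-C}|\hat G(t)|\,\di t$, which implies \eqref{local}.

\emph{The projection $D$.} In case (a) take $D=1$. In the case \eqref{scales}, divide each box into $2^{kd}$ dyadic pieces, and let $D$ project onto the functions which are constant on each piece. The Poincar\'e inequality gives $\norm{(1-D)u}\le C2^{-k}\lambda_j^{-1}\norm{\nabla u}$ on the $j$-th summand, so $\norm{(1-D)E_I}\le C_I2^{-k}$. In case (b), divide each unit cube in the same way and choose on each piece a gauge function $\varphi$ with $|\mathbf a-\nabla\varphi|\le C$. Let $D$ project onto the functions which are multiples of $e^{i\varphi}$ on each piece. Then $\norm{(1-D)u}\le C2^{-k}(\norm{(-i\nabla-\mathbf a)u}+\norm u)$, and we conclude as before.

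\emph{Uniform population.} Let $E_*$ be the midpoint of $J$, and fix a non-zero bump function $\beta$ supported in the unit ball. In normal coordinates $z$ around any point of $M$, consider
\[
f(z):=\beta(\lambda_jz/r)\,e^{i\lambda_j\sqrt{E_*}\,z_1}.
\]
In the variable $\lambda_jz$, the coefficients of $\lambda_j^{-2}\Delta$ converge to those of the Euclidean Laplacian as $j\to\infty$, uniformly on the ball of radius $r$ and in the base point. Thus $\norm{(\lambda_j^{-2}\Delta-E_*)f}\le(C/r+o(1))\norm f$. We fix $r$ large and then $j_0$ large. Then the real or the imaginary part $f'$ of $f$ is non-zero and satisfies $\norm{(H-E_*)f'}\le\frac14|J|\norm{f'}$, whence $\norm{(1-E_J)f'}\le\frac12\norm{f'}$. Every ball of radius $r+C$ in $X$ supports such a function, which concludes the proof.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AH} P.~Auscher, T.~Hyt\"onen, Orthonormal bases of regular wavelets in spaces of homogeneous type, \emph{Appl. Comput. Harmon. Anal.} 34 (2013).

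\bibitem{BTY} S.~Becker, Z.~Tao, M.~Yang, On optimal Wannier decay in dimension three, arXiv:2610.19195.

\bibitem{Bols} A.~Bols, Localization dichotomy for Hall insulators on the lattice, arXiv:2610.08278.

\bibitem{CGT} J.~Cheeger, M.~Gromov, M.~Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, \emph{J. Differential Geom.} 17 (1982).

\bibitem{CGLM} H.~Cornean, D.~Gontier, A.~Levitt, D.~Monaco, Localised Wannier functions in metallic systems, \emph{Ann. Henri Poincar\'e} 20 (2019).

\bibitem{CKP} T.~Coulhon, G.~Kerkyacharian, P.~Petrushev, Heat kernel generated frames in the setting of Dirichlet spaces, \emph{J. Fourier Anal. Appl.} 18 (2012).

\bibitem{DLL} A.~Damle, A.~Levitt, L.~Lin, Variational formulation for Wannier functions with entangled band structure, \emph{Multiscale Model. Simul.} 17 (2019).

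\bibitem{Dav} K.~R.~Davidson, Almost commuting Hermitian matrices, \emph{Math. Scand.} 56 (1985).

\bibitem{DMP} N.~Derevianko, V.~Myroniuk, J.~Prestin, On an orthogonal bivariate trigonometric Schauder basis for the space of continuous functions, \emph{J. Approx. Theory} 238 (2019).

\bibitem{Faber} G.~Faber, \"Uber die interpolatorische Darstellung stetiger Funktionen, \emph{Jahresber. Dtsch. Math.-Ver.} 23 (1914).

\bibitem{GP} D.~Geller, I.~Pesenson, Band-limited localized Parseval frames and Besov spaces on compact homogeneous manifolds, \emph{J. Geom. Anal.} 21 (2011).

\bibitem{Jaf} S.~Jaffard, Propri\'et\'es des matrices ``bien localis\'ees'' pr\`es de leur diagonale et quelques applications, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990).

\bibitem{LoSa} R.~A.~Lorentz, A.~A.~Sahakian, Orthogonal trigonometric Schauder bases of optimal degree for $C(K)$, \emph{J. Fourier Anal. Appl.} 1 (1994).

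\bibitem{LS} J.~Lu, K.~D.~Stubbs, Algebraic localization of Wannier functions implies Chern triviality in non-periodic insulators, \emph{Ann. Henri Poincar\'e} 25 (2024).

\bibitem{LT} M.~Ludewig, G.~C.~Thiang, Large-scale geometry obstructs localization, arXiv:2204.12895.

\bibitem{MMP} G.~Marcelli, M.~Moscolari, G.~Panati, Localization of generalized Wannier bases implies Chern triviality in non-periodic insulators, \emph{Ann. Henri Poincar\'e} 24 (2023).

\bibitem{MPPT} D.~Monaco, G.~Panati, A.~Pisante, S.~Teufel, Optimal decay of Wannier functions in Chern and quantum Hall insulators, \emph{Comm. Math. Phys.} 359 (2018).

\bibitem{NPW} F.~J.~Narcowich, P.~Petrushev, J.~D.~Ward, Localized tight frames on spheres, \emph{SIAM J. Math. Anal.} 38 (2006).

\bibitem{Pr1} A.~A.~Privalov, Growth of the degrees of polynomial bases and approximation of trigonometric projectors, \emph{Mat. Zametki} 42 (1987).

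\bibitem{Pr2} A.~A.~Privalov, Growth of the degrees of polynomial bases, \emph{Mat. Zametki} 48 (1990).

\bibitem{Rod} L.~Rodino, \emph{Linear Partial Differential Operators in Gevrey Spaces}, World Scientific, 1993.

\bibitem{RP} V.~Rossi, G.~Panati, Algebraic localization of generalized Wannier bases implies Roe triviality in any dimension, arXiv:2407.14235.

\bibitem{Sk} M.~A.~Skopina, Orthogonal polynomial Schauder bases in $C[-1,1]$ with optimal growth of degrees, \emph{Sb. Math.} 192 (2001).

\bibitem{SMV} I.~Souza, N.~Marzari, D.~Vanderbilt, Maximally localized Wannier functions for entangled energy bands, \emph{Phys. Rev. B} 65 (2001).

\bibitem{Ul} P.~L.~Ul'yanov, Solved and unsolved problems in the theory of trigonometric and orthogonal series, \emph{Russian Math. Surveys} 19 (1964).

\bibitem{Zw} M.~Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.

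\end{thebibliography}
\end{document}
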